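\documentclass[12pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,titlesec}
\titleformat{\subsubsection}[runin]{\normalfont\bfseries}{}{0em}{}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\DD}{\mathbb D}\newcommand{\GG}{\mathbb G}
\newcommand{\BB}{\mathbb B}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\sA}{\mathsf A}\newcommand{\sF}{\mathsf F}\newcommand{\sZ}{\mathsf Z}
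\newcommand{\sU}{\mathsf U}\newcommand{\sE}{\mathsf E}
\newcommand{\fa}{\mathfrak a}\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}\newcommand{\be}{\mathbf e}
\newcommand{\bi}{\mathbf i}\newcommand{\by}{\mathbf y}\newcommand{\bQ}{\mathbf Q}
\newcommand{\Mbar}{\overline M}\newcommand{\red}{\mathrm{red}}\newcommand{\vir}{\mathrm{vir}}
\newcommand{\no}[1]{\mathopen{:}\,#1\,\mathclose{:}}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Gr}{Gr}

\begin{document}
\title{\Large RATIONAL CURVES ON HILBERT SCHEMES OF POINTS OF K3 SURFACES AND THE HOLOMORPHIC ANOMALY EQUATION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.}
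We compute the genus zero reduced Gromov--Witten invariants of all hyperk\"ahler varieties of $K3^{[n]}$ type in all primitive curve classes, with any number of insertions. We prove that their generating series are quasi-Jacobi forms and satisfy the holomorphic anomaly equations conjectured by Oberdieck, who established them for at most three insertions. The main construction is a deformation on which the whole space of rational curves becomes a space of pencils of maps between stable bundles on a K3 surface.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Enumerative geometry is one of the reasons for building good degenerations of Hilbert schemes of points, such as those of Gulbrandsen, Halle and Hulek \cite{GHH} and of Tschanz \cite{Tsc}. For K3 surfaces the expected answers are the conjectures of Oberdieck \cite{Ob24a}, which Shafi and Tschanz \cite{ST} put forward as a target for type III degenerations. Our aim is to prove the modularity and anomaly conjectures in genus zero for primitive classes. We do this by moving the Hilbert scheme to a smooth special fibre, chosen so that the curves to be counted cannot break.

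\subsubsection*{Setup and motivation.}
We work over $\CC$ and fix $n\geq2$. Cohomology has rational coefficients unless stated otherwise, and $\deg$ is the complex degree. Let $S$ be an elliptic K3 surface with a section $\Sigma$ and fibre class $F$. Put $W=\Sigma+F$ and $\Lambda_0=\{W,F\}^\perp\subset H^2(S)$. We have
\[
H^2(S^{[n]},\ZZ)=H^2(S,\ZZ)\oplus\ZZ\delta,\qquad H_2(S^{[n]},\ZZ)=H_2(S,\ZZ)\oplus\ZZ\epsilon,
\]
where $\delta=c_1(\cO^{[n]})$ and $\epsilon$ is the exceptional curve class, so that $\delta\cdot\epsilon=1$. For $\gamma_i\in H^*(S^{[n]})$ and a class $t$ pulled back from $\Mbar_{0,N}$ (with $t=1$ if $N\leq2$), let
\[
\sF(t;\gamma_1,\dots,\gamma_N)=\sum_{d,r}q^d(-p)^r\int_{[\Mbar_{0,N}(S^{[n]},W+dF+r\epsilon)]^{\red}}t\cdot\prod_i\ev_i^*\gamma_i .
\]
Every primitive effective curve class on a variety of $K3^{[n]}$ type deforms to one of the classes $W+dF+r\epsilon$ \cite[Corollary 2]{Ob22a}. These series therefore contain the primitive genus zero invariants of all such varieties.

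\medskip
The conjectures involve the following elements of the Looijenga--Lunts--Verbitsky (LLV) algebra \cite{LL,Ver}. Here $(\,,)$ is the Beauville--Bogomolov form.
\begin{itemize}
\item For $\alpha,\alpha'\in H^2(S^{[n]})$, the derivation $\alpha\wedge\alpha'$ of $H^*(S^{[n]})$ acts on $H^2$ by $\gamma\mapsto(\alpha',\gamma)\alpha-(\alpha,\gamma)\alpha'$. We put $T_\alpha=\alpha\wedge F$, and let it act on $\sF$ by summing over the insertions. The \emph{weight} $|\gamma|$ is the eigenvalue of the derivation $\deg+W\wedge F$. In the notation of \cite{Ob24a} it is $\mathrm{wt}(\gamma)+n$.
\item The operator $U_\alpha$ is linear in $\alpha$, and equals $(\alpha,\alpha)/2$ times the Lefschetz dual of $\alpha$ when $(\alpha,\alpha)\neq0$. We put $U=U_F$.
\end{itemize}
For $I\subset\{1,\dots,N\}$ write $\gamma_I=\prod_{i\in I}\gamma_i$. If $|I|\geq2$, let $D_I$ be the virtual boundary divisor on which the markings in $I$ lie on a contracted tail, and let $\ev_I$ be evaluation at this tail. Define
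\[
\sU(\gamma_1,\dots,\gamma_N)=\sum_{|I|\geq2}D_I\cdot\ev_I^*U(\gamma_I)\prod_{j\notin I}\ev_j^*\gamma_j-\sum_i\psi_i\cdot\ev_i^*U(\gamma_i)\prod_{j\neq i}\ev_j^*\gamma_j .
\]

\subsubsection*{Main results.}
The first two theorems are Conjectures B and C of \cite{Ob24a} for $g=0$, $\ell=1$ and all $n\geq2$ and $N$. Notation for quasi-Jacobi forms is recalled in Section \ref{qjac}.

\begin{theorem}\label{thmB}
If the $\gamma_i$ are homogeneous for the weight, then $\Delta(q)\,\sF(t;\gamma_1,\dots,\gamma_N)$ is a quasi-Jacobi form of index $n-1$ and weight $\sum_i|\gamma_i|-2n+2$.
\end{theorem}

\begin{theorem}\label{thmC}
Let $\{e_i\}$ and $\{e^i\}$ be dual bases of $\Lambda_0$. The series $\sF=\sF(t;\gamma_1,\dots,\gamma_N)$ satisfies
\begin{align*}
\frac{d}{d\sA}\sF&=T_\delta\sF,\\
\frac{d}{dG_2}\sF&=2\sum_{d,r}q^d(-p)^r\int_{[\Mbar_{0,N}(S^{[n]},W+dF+r\epsilon)]^{\red}}t\cdot\sU(\gamma_1,\dots,\gamma_N)-\sum_iT_{e_i}T_{e^i}\sF .
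\end{align*}
\end{theorem}

Both are deduced from a closed formula, Theorem \ref{closed formula}, which computes each series by finitely many differentiations of a polynomial. The formula in turn rests on the following description of the moduli space.

\begin{theorem}\label{thmA}
Let $\beta$ be a primitive effective curve class on a projective variety $X$ of $K3^{[n]}$ type. The pair $(X,\beta)$ deforms to a pair $(M(v),\beta)$, where $M(v)$ is a moduli space of stable bundles on a K3 surface, such that for suitable Mukai vectors $a$ and $b=a+v$ there is an isomorphism of schemes
\[
\Mbar_{0,0}(M(v),\beta)\cong\{(A,B,\Pi)\mid A\in M(a),\ B\in M(b),\ \Pi\in\Gr(2,\Hom(A,B))\}.
\]
The right hand side is the zero scheme of a section of a vector bundle on a Grassmann bundle over $M(a)\times M(b)$, and the reduced virtual class is its localised Euler class in rational homology.
\end{theorem}

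We do not treat imprimitive classes, which are the subject of the multiple cover conjecture of \cite{Ob22a}, or positive genus. For $n\geq3$ the invariants of genus at least two vanish for dimension reasons, so the only other genus is one.

\subsubsection*{Background.}
Oberdieck \cite{Ob18} determined the genus zero primitive theory of $S^{[2]}$, evaluated several series for all $n$, and conjectured the quasi-Jacobi property in genus zero. In \cite{Ob24a} he formulated the anomaly equations and proved both conjectures for $g=0$ and $N\leq3$, in all curve classes. His proof passes to the threefold $S\times\PP^1$ by Nesterov's quasimap wall-crossing \cite{Nes,Ob24b} and then uses the Gromov--Witten/pairs correspondence. It relies on the fact that a rational curve with three markings has no moduli. Our argument uses neither of these correspondences.

Several ideas below are borrowed. Rational curves of minimal degree in moduli of bundles on a curve were described by extensions by Mu\~noz \cite{Mun} and Sun \cite{Sun}. Controlling stability by a degree that is as small as possible is a device of Yoshioka \cite{Yos99}. Virtual classes of degeneracy loci over products of Hilbert schemes were studied by Gholampour and Thomas \cite{GT}, and used for K3 surfaces in \cite{Ob24b}. We rely on Markman's operators \cite{Mar08}, in the form given in \cite{Ob22b}, and on formulae of Li, Qin and Wang \cite{LQW} and of Carlsson and Okounkov \cite{CO}. Traces containing one Carlsson--Okounkov operator give quasi-modular forms \cite{Car,QY,ACCX,HM}; ours contain two. The local operators of Section \ref{local} are an explicit instance of Zhu's change of coordinate \cite{Zhu}.

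\subsubsection*{Organisation.}
Section \ref{background} collects the results that we quote. In Section \ref{curves} we prove Theorem \ref{thmA} and express the invariants as residues. In Section \ref{trace} we sum these residues as a trace and evaluate it. Theorems \ref{thmB} and \ref{thmC} are proved in Section \ref{modularity}.

\section{Background}\label{background}

\subsection{Descendents on moduli of sheaves}

The Mukai lattice $\Lambda$ of a K3 surface is its integral cohomology, with the pairing
\[
\langle(r,l,s),(r',l',s')\rangle=l\cdot l'-rs'-r's .
\]
A family $\cE$ of sheaves over a base $T$ has a \emph{Mukai class} $\be=\ch(\cE)\sqrt{\td}=\sum_ke_k$, with $e_k\in H^{2k}(T)\otimes\Lambda$. Here $\sqrt{\td}=1+\pt$ is taken on the surface.

\begin{definition}
Consider polynomials $P$ in symbols $x_k(\alpha)$, for $k\geq1$, which are linear in $\alpha\in\Lambda_\QQ$. We evaluate them on $\be$ by $x_k(\alpha)=\langle e_k,\alpha\rangle$. For $u\in\Lambda$, let $\DD_u$ be the algebra of those $P$ for which $P(e^c\be)=P(\be)$ holds identically when $e_0=u$ and $c$ has degree one.
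\end{definition}

Let $u$ be a primitive algebraic Mukai vector of positive rank, and $M(u)$ the moduli space of stable sheaves for a generic polarisation. A universal sheaf, possibly twisted, has a rational Mukai class $\mathbf u$, defined up to a factor $e^c$. Evaluation on $\mathbf u$ gives a homomorphism $\xi\colon\DD_u\to H^*(M(u))$. Twisting will play no role, since Grassmann bundles of twisted bundles are ordinary schemes and rational Chern class computations are unchanged.

\begin{theorem}[Mukai, Yoshioka, Markman]\label{markman}\leavevmode
\begin{enumerate}
\item $M(u)$ is empty if $u^2<-2$, and is otherwise a smooth projective variety of dimension $u^2+2$. If $u^2=2n-2$, it is of $K3^{[n]}$ type, $\xi$ is surjective, and $\alpha\mapsto\xi x_1(\alpha)$ is an isometry $u^\perp\to H^2(M(u),\ZZ)$.
\item Let $g$ be an isometry between the rational Mukai lattices of two K3 surfaces, with $g(u)=u'$. There is a graded ring isomorphism $\gamma(g)\colon H^*(M(u))\to H^*(M(u'))$ which preserves integrals and satisfies $(\gamma(g)\otimes g)\mathbf u=e^c\mathbf u'$ for some $c$. If $u^2>0$, the resulting action of $\mathfrak{so}(u^\perp)$ is that of the LLV algebra.
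\item If $u^2>0$, $g$ is integral and $\gamma(g)$ preserves the orientation of positive three-spaces in $H^2$, then $\gamma(g)$ is a parallel transport operator.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) see \cite{Muk,Yos01,Mar02}. For (2) with $u^2>0$ see \cite{Mar08} and \cite[Theorem 2.4]{Ob22b}. The case $u^2=-2$ is trivial. If $u^2=0$, then $M(u)$ is a K3 surface and $\alpha\mapsto\langle\mathbf u,\alpha\rangle\sqrt{\td_{M(u)}}$ is an isometry of rational Mukai lattices \cite{Muk}. So $g$ induces an isometry $H^*(M(u))\to H^*(M(u'))$ preserving the rank. Such a map is an isometry of $H^2$ followed by multiplication by some $e^c$, as required.

For (3), put $D=(-1)^{\deg}$. The proof of (1) joins $M(u)$ to $M(u')$ by deformations of the surface and by isomorphisms induced by Fourier--Mukai functors and dualisation. Each step acts as $\gamma(g_0)$ or $D\gamma(g_0)$ with $g_0$ integral. By \cite[Theorem 1.6]{Mar08}, one of $\gamma(h)$ and $D\gamma(h)$ is a monodromy operator for every integral $h$ fixing $u$. Hence one of $\gamma(g)$ and $D\gamma(g)$ is a parallel transport operator, and the second reverses the orientation.
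\end{proof}

For $u^2>0$ we identify $H_2(M(u),\ZZ)$ with $\Lambda/\ZZ u$, so that the class of $a$ has degree $\langle a,\alpha\rangle$ on $\xi x_1(\alpha)$. For $S^{[n]}$ the Mukai vector is $v=1-(n-1)\pt$, and
\begin{equation}\label{divisors}
\xi x_1(\alpha)=-\alpha\quad(\alpha\in H^2(S)),\qquad\xi x_1(1+(n-1)\pt)=\delta .
\end{equation}

\subsection{Reduced invariants}\label{reduced}

We need two facts about the reduced class \cite{MP,KL}.

The first is deformation invariance \cite[Sections 1.5 and 2.2]{Ob22a}. Suppose that a parallel transport operator between projective varieties of $K3^{[n]}$ type sends $\beta$ to $\beta'$, and that each of these is a Hodge class which is positive on some K\"ahler class. Then the operator identifies the reduced invariants in the two classes. It is enough that each class be positive on some nef divisor.

The second is Siebert's formula \cite{Sie}. If the moduli space $M$ is a projective scheme, its virtual class is a component of $c(T^{\vir})^{-1}\cap c_F(M)$, where $c_F$ is Fulton's canonical class. The reduced class is defined by the same cone, viewed in the kernel of a surjection from the obstruction bundle to $\cO$. It is therefore the component of the same expression in one dimension higher.

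\subsection{Operators on Hilbert schemes}

On $H^*(S)$ we write $(\alpha,\beta)=\int_S\alpha\beta$. We use the Nakajima operators on $\bigoplus_kH^*(S^{[k]})$ with the conventions of \cite{LQW}. Thus $\fa_{-m}$ adds $m$ points for $m>0$, its adjoint is $(-1)^m\fa_m$, and
\[
[\fa_m(\alpha),\fa_{m'}(\beta)]=-m\,\delta_{m+m',0}\,(\alpha,\beta).
\]
Define an $H^*(S)$-valued field $J(w)$ and vertex operators $V_\lambda(w)$ by
\begin{gather*}
(\alpha,J(w))=\sum_{m\neq0}\fa_m(\alpha)e^{-mw},\\
V_\lambda(w)=\exp\Big(-\sum_{m>0}\frac{\fa_{-m}(\lambda)}me^{mw}\Big)\exp\Big(\sum_{m>0}\frac{\fa_m(\lambda)}me^{-mw}\Big).
\end{gather*}
Products of fields use the cup product on $S$, colons denote normal ordering, and $\oint$ takes the constant term in $e^w$.

Let $\bi_k$ be the Mukai class of the universal ideal sheaf $\mathcal I_k$ of $S^{[k]}$, and let $\bi$ be the $H^*(S)$-valued operator of multiplication by these classes. For a K3 surface, \cite[Theorem 4.6]{LQW} reads
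\begin{equation}\label{LQW}
\bi=(1+\pt)\oint\no{e^{J(w)}\big(1-\pt\cdot J''(w)\big)} .
\end{equation}
(That theorem is stated for $\ch(\cO_{\mathcal Z})\td_S$, with $\mathcal Z$ the universal subscheme. Removing $\td_S$ changes its coefficient $s(\lambda)-2$ into $s(\lambda)=\sum\lambda_i^2$, which gives the term $J''$.)

For a line bundle $L$, let $\sE=\chi(L)\cO-\RHom(\mathcal I_k,\mathcal I_l\otimes L)$, a class of rank $k+l$ on $S^{[k]}\times S^{[l]}$. Let $z$ be an equivariant parameter and put $\lambda=L+z\cdot1$. By \cite{CO} (see also \cite{GT} for the vanishing), $c_i(\sE)=0$ for $i>k+l$, and
\begin{equation}\label{CO}
\sum_ic_i(\sE)z^{k+l-i}\ \text{ is the kernel of }\ V_\lambda(\pi i)\colon H^*(S^{[k]})\to H^*(S^{[l]})[z].
\end{equation}
Sign conventions for this formula vary. Ours are fixed by the cases $k=0$ and $l=0$, where it is Lehn's formula for top Chern classes of tautological bundles \cite{Leh}.

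Finally, for $\alpha\in H^2(S)$ we have, by \cite{Ob21},
\begin{equation}\label{U}
U_\alpha=-\sum_{m\neq0}\frac1{m^2}\fa_{-m}(\alpha)\fa_m(1).
\end{equation}

\begin{lemma}\label{second order}
$U$ is a differential operator of order at most two on the algebra $H^*(S^{[n]})$. That is, with $\{\gamma,\gamma'\}=U(\gamma\gamma')-\gamma U(\gamma')-\gamma'U(\gamma)$, we have
\[
U(\gamma_I)=\sum_{i\in I}U(\gamma_i)\gamma_{I\setminus i}+\sum_{\{i,j\}\subset I}\{\gamma_i,\gamma_j\}\gamma_{I\setminus\{i,j\}} .
\]
\end{lemma}

\begin{proof}
The degree lowering part of the complex LLV algebra is an irreducible representation of $\mathfrak{so}(H^2)$, which acts on cohomology by derivations. The operators of order at most two form a subrepresentation. It is nonzero, since it contains contraction with the Poisson bivector on Dolbeault cohomology.
\end{proof}

\subsection{Quasi-Jacobi forms}\label{qjac}

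Put $p=e^x$ and
\begin{gather*}
\Theta=(p^{1/2}-p^{-1/2})\prod_{m\geq1}\frac{(1-pq^m)(1-p^{-1}q^m)}{(1-q^m)^2},\qquad\sA(x)=\partial_x\log\Theta,\\
\Delta(q)=q\prod_{m\geq1}(1-q^m)^{24},\qquad G_k=-\frac{B_k}{2k}+\sum_{m\geq1}\sum_{d\mid m}d^{k-1}q^m\quad(k\text{ even}).
\end{gather*}
The ring $\cR=\QQ[\sA,G_2,\wp,\wp',G_4]$ is free on generators of weights $1,2,2,3,4$. The quasi-Jacobi forms of weight $k$ and index $m$ are the elements of $\Theta^{2m}\cR_{k+2m}\otimes\CC$ which are holomorphic for all $x$ \cite{IOP}, \cite[Section 2]{Ob24a}. The operators $d/dG_2$ and $d/d\sA$ are the partial derivatives in $\cR$, with $\Theta$ and $\Delta$ held constant. We will use
\begin{equation}\label{expansions}
\sA'=-\wp-2G_2,\qquad\sA(u)=\frac1u-2\sum_{k\geq2\text{ even}}G_k\frac{u^{k-1}}{(k-1)!}.
\end{equation}

\section{The space of rational curves}\label{curves}

Throughout this section, $v$ and $a$ are a basis of a primitive sublattice of $\Lambda$, with $v^2=2n-2$, and $b=a+v$. The class $\beta$ of $a$ in $\Lambda/\ZZ v$ is then primitive. Conversely, any lift $a$ of a primitive class will do.

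\subsection{Choosing the model}\label{model}

Choose an integer $j\geq0$ with $((j+\tfrac12)v-a)^2>0$, and put $a_0=a-jv$. For a large integer $m$ let
\[
f=v-2a_0,\qquad h=mv-(2m+1)a_0 .
\]
Then $h^2>0$, and $v=(2m+1)f-2h$, $a_0=mf-h$. Take a K3 surface $S'$ with Picard group $\ZZ H$, where $H$ is ample and $H^2=h^2$. The assignment
\[
f\longmapsto(1,0,-f^2/2),\qquad h\longmapsto(0,H,-\langle f,h\rangle)
\]
is a primitive isometric embedding of $\ZZ v\oplus\ZZ a$ in the Mukai lattice of $S'$. It extends to an isometry $g$ of Mukai lattices, and the orthogonal complement of its image contains a hyperbolic plane \cite[Theorem I.2.9]{BHPV}. We use $g$ to identify the two lattices. We are free to change its effect on orientations, by composing with the reflection in a vector of square $2$ orthogonal to $v$ and $a$.

For a sheaf or Mukai vector $G$ on $S'$ with $c_1(G)=d(G)H$, define the additive function
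\[
\nu(G)=-2\rk(G)-(2m+1)\,d(G).
\]
The vector $v$ has $(\rk,d)=(2m+1,-2)$ and $a_0$ has $(\rk,d)=(m,-1)$. Hence
\[
\nu(v)=0,\qquad\nu(a_0)=\nu(a)=\nu(b)=1 .
\]
For each $u\in\{v,a_0,a,b\}$ the integers $\rk(u)$ and $d(u)$ are coprime, so stability means slope stability. We take $m$ so large that $u^2-2\rk(u)<-2$ for these four vectors. Since $(u+\ell\,\pt)^2=u^2-2\ell\rk(u)$, we obtain:
\begin{equation}\label{no points}
\text{no stable sheaf has Mukai vector }u+\ell\,\pt\text{ with }\ell>0 .
\end{equation}
Applying this to double duals shows that the stable sheaves with these four Mukai vectors are locally free.

The slope is a decreasing affine function of $\nu/\rk$, which gives two rules.
\begin{itemize}
\item A torsion-free sheaf $G$ with $\nu(G)=1$ is stable if and only if $\nu(G')\geq1$ for every nonzero $G'\subset G$.
\item Let $E\in M(v)$ and $0\neq G\subset E$. Then $\nu(G)\geq0$, with equality only if $E/G$ has finite length. If $\nu(G)=1$, then $G$ has rank $m$ and, by the first rule, is stable.
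\end{itemize}

\begin{lemma}\label{stability}
\leavevmode
\begin{enumerate}
\item For $A\in M(a)$ and $B\in M(b)$, every nonzero map $A\to B$ is injective, and its cokernel lies in $M(v)$.
\item Let $0\to A\to B\to E\to0$ be a nonsplit extension, where $E\in M(v)$ and $A$ is a stable bundle with $\nu(A)=1$. Then $B$ is stable.
\end{enumerate}
\end{lemma}

\begin{proof}
In both parts, $\Ext^1(T,A)=0$ for $T$ of finite length, because $A$ is locally free.

(1) The image has $\nu\geq1$, so the kernel has $\nu\leq0$ and vanishes. A subsheaf $G$ of the cokernel has $\nu(G)\geq0$, since its preimage in $B$ has $\nu=\nu(G)+1$. This excludes torsion of dimension one, and torsion of finite length would lift to $B$. The cokernel is thus torsion-free and slope semistable, hence stable.

(2) Suppose $0\neq G\subset B$ has $\nu(G)\leq0$. Then $G\cap A=0$ and $G$ maps isomorphically to a subsheaf of finite colength in $E$. The extension class dies in $\Ext^1(G,A)$, so it comes from $\Ext^1(E/G,A)=0$. This is a contradiction.
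\end{proof}

\subsection{Rational curves are pencils}

A map $\PP^1\to M(v)$ comes from a vector bundle $\cE$ on $S'\times\PP^1$, unique up to twisting by $\cO_{\PP^1}(i)$. Let $\rho$ be the projection to $S'$. By Riemann--Roch, the class of the map in $\Lambda/\ZZ v$ is the Mukai vector of $R\rho_*\cE(i)$, for any $i$. We denote the value of $\nu$ on this class by $\nu(\cE)$.

\begin{proposition}\label{pushforward}
If the map is not constant, then $\nu(\cE)\geq1$. If its class is $\beta$, then after twisting $\cE$ the complexes $R\rho_*\cE(-1)$ and $R\rho_*\cE$ are stable bundles with Mukai vectors $a$ and $b$.
\end{proposition}

\begin{proof}
The sheaves $G_i=\rho_*\cE(i)$ are reflexive, hence locally free, and vanish for $i\ll0$. Let $i_0$ be the first index with $G_{i_0}\neq0$. For any $y\in\PP^1$ there is an exact sequence
\begin{equation}\label{les}
0\to G_{i-1}\to G_i\to\cE_y\to R^1\rho_*\cE(i-1)\to R^1\rho_*\cE(i).
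\end{equation}
The images $I_i\subset\cE_y$ of the $G_i$ increase with $i$, and $I_{i_0}\cong G_{i_0}$. As $R^1\rho_*\cE(i)=0$ for $i\gg0$, we have
\[
\nu(\cE)=\sum_{i\geq i_0}\nu(I_i),
\]
and all the terms are nonnegative. If $\nu(G_{i_0})=0$, then for every $y$ the bundle $G_{i_0}$ has finite colength in $\cE_y$, so equals it, and the map is constant. This proves the first claim.

Suppose that the class is $\beta$, so that $\nu(\cE)=1$. Then $G_{i_0}$ is stable of rank $m$, and for $i>i_0$ the sheaf $I_i$ has finite colength $\ell_i$. For $i\gg0$ the Mukai vector of $G_i$ is congruent to $a_0$ modulo $v$. Comparing ranks, we find that $G_{i_0}$ has Mukai vector $a_0+(\sum\ell_i)\pt$. By \eqref{no points}, all $\ell_i$ vanish.

The last map in \eqref{les} is therefore injective for $i>i_0$, which gives $R^1\rho_*\cE(i)=0$ for $i\geq i_0$. For $i>i_0$ and every $y$ we obtain an extension $0\to G_{i-1}\to G_i\to\cE_y\to0$. By the Krull--Schmidt theorem, $G_i$ has only finitely many direct summands up to isomorphism, so the extension is nonsplit for some $y$. By Lemma \ref{stability}(2) and induction, $G_i$ is stable with Mukai vector $a_0+(i-i_0)v$ for all $i\geq i_0$. These vectors include $a$ and $b$.
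\end{proof}

Let $\cA$ and $\cB$ be universal bundles for $M(a)$ and $M(b)$. By stability, $\Ext^2(A,B)=\Hom(B,A)^\vee=0$. So $\RHom(\cA,\cB)$ is represented by a complex $V_0\to V_1$ of vector bundles on $M(a)\times M(b)$. Let $\Pi$ be the tautological subbundle on $\Gr(2,V_0)$, and let $\GG$ be the zero scheme of $\Pi\to V_1$. It represents the functor of triples $(A,B,\Pi)$ in Theorem \ref{thmA}, and carries the localised Euler class $[\GG]^{\vir}$ of $\Pi^\vee\otimes V_1$.

\begin{proposition}\label{isomorphism}
We have $\Mbar_{0,0}(M(v),\beta)\cong\GG$. The universal curve is the bundle of lines $\pi\colon\PP(\Pi)\to\GG$, and the universal map $\phi\colon\PP(\Pi)\to M(v)$ is given by
\begin{equation}\label{beilinson}
0\to\cA\otimes\cO(-1)\to\cB\to\cE\to0 .
\end{equation}
The reduced virtual class equals $[\GG]^{\vir}$ in rational homology.
\end{proposition}

\begin{proof}
Since $\nu(\beta)=1$, Proposition \ref{pushforward} shows that a stable map of class $\beta$ has exactly one component which is not contracted, and that this component is not a multiple cover. With no markings, the domain is then $\PP^1$ and there are no automorphisms.

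Consider a family of such maps. \'Etale locally on the base, it is given by a bundle $\cE$ normalised as in Proposition \ref{pushforward}, unique up to a line bundle from the base. The higher direct images of $\cE(-1)$ and $\cE$ vanish, so their direct images are locally free and commute with base change. They define a map to $M(a)\times M(b)$. The resolution of the diagonal of $\PP^1$ presents $\cE$ in the form \eqref{beilinson}, which defines a map to $\GG$. Conversely, by Lemma \ref{stability}(1), the sequence \eqref{beilinson} defines a family of stable maps of class $\beta$ over $\GG$. These constructions are mutually inverse and descend.

In K-theory, $\phi^*T_{M(v)}=2\cO-\RHom_{S'}(\cE,\cE)$, and similarly for $M(a)$ and $M(b)$. Expand this using \eqref{beilinson}, together with $R\pi_*\cO(1)=\Pi^\vee$ and $R\pi_*\cO(-1)=0$. The virtual tangent bundle of the space of stable maps becomes
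\[
R\pi_*\phi^*T_{M(v)}-R\pi_*T_\pi=T_{M(a)}+T_{M(b)}+(V_0-V_1-\Pi)\otimes\Pi^\vee-\cO .
\]
Apart from the last term, this is the virtual tangent bundle of $\GG$. The two classes therefore agree by Siebert's formula (Section \ref{reduced}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume that $(X,\beta)=(S^{[n]},W+dF+r\epsilon)$. By \eqref{divisors} we can take
\begin{equation}\label{va}
v=1-(n-1)\pt,\qquad a=-(W+dF+r\,\pt),
\end{equation}
or replace $a$ by any vector congruent to it modulo $v$. Choose $g$ in Section \ref{model} so that $\gamma(g)$ preserves orientations. It is then a parallel transport operator. On $S^{[n]}$ the class $\beta$ is positive on the nef divisor $F$. On $M(v)$ it is positive on the Donaldson determinant line bundle, which is nef \cite[Theorem 8.2.8]{HL} and has degree $H^2\cdot\nu$ on curves. The two pairs are thus deformation equivalent, and Proposition \ref{isomorphism} applies.
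\end{proof}

The comparison of invariants given by this argument does not require $W+dF+r\epsilon$ to be effective.

\subsection{The residue formula}

Let $\ba$ and $\bb$ be the Mukai classes of $\cA$ and $\cB$, and put
\[
C(z)=\sum_ic_i\big(-\RHom(\cA,\cB)\big)z^{\langle a,b\rangle-i},\qquad P[z]=P(e^z\bb-\ba)\quad(P\in\DD_v).
\]
We write $\Res_z$ for the coefficient of $z^{-1}$. We write $\langle\gamma_1,\dots,\gamma_N\rangle_\beta$ for the reduced invariant with $t=1$.

\begin{proposition}\label{residue}
Let $\gamma_i=\xi(P_i)$.
\begin{enumerate}
\item We have
\[
\langle\gamma_1,\dots,\gamma_N\rangle_\beta=-\frac12\Res_{z_1}\Res_{z_2}\int_{M(a)\times M(b)}(z_1-z_2)^2C(z_1)C(z_2)\prod_i\frac{P_i[z_1]-P_i[z_2]}{z_1-z_2}.
\]
\item Define $\langle\omega\gamma_1,\gamma_2,\dots,\gamma_N\rangle_\beta$ by replacing the first factor of the product with $-P_1[z_1]-P_1[z_2]$. Then
\[
\langle\psi_1\gamma_1,\gamma_2,\dots,\gamma_N\rangle_\beta=\langle\omega\gamma_1,\gamma_2,\dots,\gamma_N\rangle_\beta+\sum_{j\geq2}\langle\gamma_2,\dots,\gamma_1\gamma_j,\dots,\gamma_N\rangle_\beta .
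\]
\item The class $\Res_zP[z]C(z)$ depends only on $\xi(P)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The space $\Mbar_{0,N}(M(v),\beta)$ is the fibrewise Fulton--MacPherson space of $\pi$, and its reduced class is the flat pullback of $[\GG]^{\vir}$. The evaluation maps factor through the fibrewise birational morphism to the $N$-th fibre power of $\PP(\Pi)$. Hence
\[
\langle\gamma_1,\dots,\gamma_N\rangle_\beta=\int_{[\GG]^{\vir}}\prod_i\pi_*\phi^*\gamma_i .
\]
Let $\zeta=c_1(\cO(1))$ and let $z_1,z_2$ be the Chern roots of $\Pi^\vee$. By \eqref{beilinson}, $\phi^*\gamma_i=P_i[\zeta]$, whose pushforward is the divided difference in (1). Now use the Gysin formula for a Grassmann bundle: for a symmetric polynomial $R$, the class $R(z_1,z_2)\cap[\GG]^{\vir}$ pushes forward to
\[
-\tfrac12\Res_{z_1}\Res_{z_2}(z_1-z_2)^2R(z_1,z_2)C(z_1)C(z_2).
\]

For (2), the class $\psi_1$ pushes forward to $c_1(\omega_\pi)$ on the first factor plus the diagonals $\Delta_{1j}$. Also $c_1(\omega_\pi)=z_1+z_2-2\zeta$, so $\pi_*(c_1(\omega_\pi)P[\zeta])=-P[z_1]-P[z_2]$.

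For (3), the zero scheme of $\cO(-1)\to V_1$ in $\PP(V_0)$ maps to $M(v)$ by Lemma \ref{stability}(1). The class in question is obtained by pulling back $\xi(P)$, capping with the localised Euler class and pushing forward.
\end{proof}

\begin{remark}\label{transport}
By Riemann--Roch, $\ch(-\RHom(\cA,\cB))=\sum_{k,l}(-1)^k\langle\ba_k,\bb_l\rangle$. Multiplying $\ba$ or $\bb$ by some $e^c$ translates the variables $z$, $z_1$, $z_2$ by a common nilpotent class, and leaves the residues unchanged. By Theorem \ref{markman}(2), we may therefore evaluate the expressions in Proposition \ref{residue} after applying any isometry which takes $a$ and $b$ to algebraic vectors of positive rank.
\end{remark}

\section{The trace construction}\label{trace}

\subsection{Passing to Hilbert schemes}\label{passing}

We return to the elliptic surface $S$ and the vectors \eqref{va}. Let $\varphi$ be the isometry of $\Lambda$ which is the identity on $\Lambda_0$ and satisfies
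\[
\varphi(1)=W,\qquad\varphi(\pt)=-F,\qquad\varphi(W)=-1,\qquad\varphi(F)=\pt .
\]
Put $L=\varphi(v)=W+(n-1)F$ and $\lambda=L+z$. Then $\varphi(a)$ and $\varphi(b)$ are the Mukai vectors of $\mathcal I_k(rF)$ and $\mathcal I_l(L+rF)$, where
\[
k=d+1,\qquad l=d+n+r .
\]
If $k<0$ or $l<0$, then $M(a)$ or $M(b)$ is empty and the invariants vanish. Otherwise Remark \ref{transport} lets us work on $S^{[k]}\times S^{[l]}$. As $\chi(L)=n+1$, the class $z^{n+1}C(z)$ becomes the kernel \eqref{CO}. To describe $P[z]$, put
\[
\by=e^{\lambda}\bi_l-\bi_k=\sum_iy_i ,
\]
where $y_i$ has degree $i$ in $z$ and the Hilbert schemes together. We have $y_0=L+s\cdot\pt$ with $s=-r$, and so
\begin{equation}\label{hat}
P[z]=\widehat P(\by),\qquad\text{where }\ \widehat P(\by)=P\big(\varphi^{-1}(e^{-sF}\by)\big).
\end{equation}
We regard $\widehat P$ as a polynomial in $s$ and the coordinates of the $y_i$ for $i\geq1$. As such it does not depend on $d$ or $r$.

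Grade $\DD_v$ by giving $x_i(W)$, $x_i(F)$ and $x_i(\alpha)$, for $\alpha\perp W,F$, the weights $i+1$, $i-1$ and $i$. By Theorem \ref{markman}(2), $\xi$ preserves weights. Likewise $T_\delta$ and the $T_\alpha$, for $\alpha\in\Lambda_0$, lift to derivations of $\DD_v$ through $\mathfrak{so}(v^\perp)$.

\begin{lemma}\label{hat properties}
\leavevmode
\begin{enumerate}
\item Give the $H^{2j}(S)$-component of $y_i$ the weight $i+j-1$. Then $P\mapsto\widehat P$ preserves weights.
\item The derivative of $\widehat P$ in the direction $\gamma\cdot\by$ is zero for $\gamma=1$ and $\gamma=F$. It is $\widehat{T_\gamma P}$ for $\gamma\in\Lambda_0$, and $-\widehat{T_\delta P}$ for $\gamma=W$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $s$ has weight one, multiplication by $e^{-sF}$ respects the weights, and (1) follows from the definition of $\varphi$.

In (2), the case $\gamma=1$, where the direction is $y_i\mapsto y_{i-1}$, is the definition of $\DD_v$. Multiplying $\by$ by $e^{tF}$ replaces $s$ by $s+t$, which settles $\gamma=F$. If $\gamma\in H^2(S)$ is orthogonal to $L$, then multiplication by $e^{t\gamma}$ fixes $s$. The induced derivation kills $x_i(F)$ and sends
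\[
x_i(W)\mapsto x_i(\varphi^{-1}\gamma),\qquad x_i(\alpha)\mapsto-\langle\varphi^{-1}\gamma,\alpha\rangle x_i(F)\quad(\alpha\perp W,F).
\]
It is therefore $\varphi^{-1}\gamma\wedge F$. For $\gamma\in\Lambda_0$ this is $T_\gamma$. For $\gamma=W-(n-1)F$ we have $\varphi^{-1}\gamma=1+(n-1)\pt$, and it is $-T_\delta$ by \eqref{divisors}.
\end{proof}

\subsection{Local operators}\label{local}

We now show that multiplying the kernel \eqref{CO} by $\widehat P(\by)$ gives an operator built from finitely many derivatives of $J$ at a single point.

\subsubsection*{The algebra $\BB$.}
Let $J_0,J_1,\dots$ be variables with values in $H^*(S)$, and let $\BB$ be the polynomial algebra over $\QQ[z]$ in their coordinates. We give $J_j$ the weight $j+1$ and $z$ the weight zero. Let $\partial_j(\gamma)$ be the derivation which translates $J_j$ by $\gamma$, and define the $H^*(S)$-valued derivation $\partial_j$ by $(\gamma,\partial_j)=\partial_j(\gamma)$. Given an $H^*(S)$-valued power series $m(u)$ and a symmetric scalar power series $g(u,u')$, put
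\begin{equation}\label{gaussian}
\Gamma(m,g)=\exp\Big(\sum_j\partial_j\big(m^{(j)}(0)\big)+\frac12\sum_{i,j}(\partial_u^i\partial_{u'}^jg)(0,0)\,(\partial_i,\partial_j)\Big).
\end{equation}
This operator translates the series $\sum J_ju^j/j!$ by $m(u)$, and sums over all contractions of pairs of such series by $g(u,u')\Delta_S$, where $\Delta_S$ is the diagonal class. On any polynomial the sum is finite.

\begin{definition}
Let $\kappa(u)=\log(2\sinh(u/2)/u)$. For $\lambda,\mu\in H^2(S)\oplus\QQ z$, let $\Gamma=\Gamma(m,g)$ with
\[
m(u)=\mu+\lambda/2+\lambda\kappa'(u),\qquad g(u,u')=\kappa''(u-u').
\]
For $\Phi\in\BB$ define
\[
Y_{\lambda,\mu}(\Phi;w)=\no{(\Gamma\Phi)\big(J(w),J'(w),\dots\big)\,V_\lambda(w)} .
\]
\end{definition}

The Heisenberg relations give, for every $m\neq0$,
\begin{equation}\label{modes}
[\fa_m(\gamma),Y_{\lambda,\mu}(\Phi;w)]=e^{mw}\,Y_{\lambda,\mu}\Big((\gamma,\lambda)\Phi-\sum_jm^{j+1}\partial_j(\gamma)\Phi;w\Big).
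\end{equation}

\begin{lemma}\label{injective}
If $Y_{\lambda,\mu}(\Phi;\pi i)$ is divisible by $z^e$, then so is $\Phi$.
\end{lemma}

\begin{proof}
Comparing powers of $m$ in \eqref{modes}, we see that the set of such $\Phi$ is stable under all $\partial_j(\gamma)$. If $\Phi$ is nonzero modulo $z^e$, then some derivative of it is a nonzero constant modulo $z^e$. This is impossible, as $V_\lambda$ has vacuum coefficient $1$.
\end{proof}

\subsubsection*{Multiplication by $\by$.}
Define $H^*(S)$-valued operators on $\BB$ by
\begin{gather*}
\cJ(u)=\frac\lambda u+\sum_{j\geq0}J_j\frac{u^j}{j!}-\sum_{j\geq0}\frac{(j+1)!}{u^{j+2}}\partial_j,\\
\bQ_\lambda=\sum_m\bQ^{(m)}_\lambda,\qquad\bQ_\lambda^{(m)}=\Res_u\no{h_m(\cJ(u))},\qquad h_m(J)=\frac{J^m}{m!}-\pt\cdot J''\frac{J^{m-3}}{(m-3)!}.
\end{gather*}
Normal ordering puts the derivations on the right, and terms with negative exponents are omitted. The coefficient of $u^i$ in $\cJ$ has weight $i+1$, so
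\begin{equation}\label{Q properties}
\bQ^{(m)}_\lambda\text{ has weight }m-1,\qquad[\partial_0(\gamma),\bQ_\lambda^{(m)}]=\gamma\cdot\bQ_\lambda^{(m-1)} .
\end{equation}

\begin{proposition}\label{commutator}
We have
\[
e^{\mu+\lambda}\bi\circ Y_{\lambda,\mu}(\Phi;w)-Y_{\lambda,\mu}(\Phi;w)\circ e^\mu\bi=Y_{\lambda,\mu}(\bQ_\lambda\Phi;w).
\]
Here $\bQ^{(m)}_\lambda$ corresponds to the parts of $e^{\mu+\lambda}\bi$ and $e^\mu\bi$ of total degree $m$ in the Hilbert scheme, $z$ and $S$.
\end{proposition}

\begin{proof}
By \eqref{LQW}, the part of $e^\mu\bi$ of total degree $m$ is $\oint\no{(h_m+\pt\cdot h_{m-2})(J+\mu)}$. Place this integrand at $w+u$ and apply Wick's theorem. The contraction of $J(w+u)$ with $J(w+u')$ is
\[
\big(-(u-u')^{-2}+\kappa''(u-u')\big)\Delta_S .
\]
Its contraction with $V_\lambda(w)$ is $\lambda(\frac12\coth\frac u2\mp\frac12)$. The upper sign applies when $J$ stands on the left, where we expand in $\operatorname{Re}u>0$, and the lower sign when it stands on the right, where we expand in $\operatorname{Re}u<0$.

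After adding $\mu+\lambda$ on the left and $\mu$ on the right, the total translation of $J(w+u)$ is $\lambda/u+m(u)$ in both cases. So each matrix coefficient of the two products is the expansion of one rational function of $e^u$, with poles only at $u\in2\pi i\ZZ$. The difference of the two constant terms is its residue at $u=0$.

The polar parts $\lambda/u$ and $-(u-u')^{-2}\Delta_S$ are exactly the terms with negative powers of $u$ in $\cJ(u)$. They produce $\bQ^{(m)}_\lambda\Phi$. The regular parts produce all the terms of $\Gamma$ applied to this element, except for the contractions between two factors of $h_m$. Such a contraction contributes the Euler class $24\,\pt$, so it occurs at most once and never in the term containing $J''$. Since $\kappa''(0)=1/12$, these contractions sum to $\pt\cdot h_{m-2}$, which is the remaining term of the integrand.
\end{proof}

From now on $\lambda=L+z$, $\bQ=\bQ_\lambda$ and $Y(\Phi)=Y_{\lambda,0}(\Phi;\pi i)$. Let $[\Phi]\in H^*(S^{[k]}\times S^{[l]})[z]$ be the kernel of $Y(\Phi)$. By \eqref{CO} and Proposition \ref{commutator},
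\begin{equation}\label{kernel}
[1]=z^{n+1}C(z),\qquad[\bQ\Phi]=\by\cdot[\Phi].
\end{equation}
By Lemma \ref{injective}, the components of $\bQ$ commute. We make $\BB$ into a $\DD_v$-module by letting $P$ act as $\widehat P(\bQ)$. By Lemma \ref{hat properties} and \eqref{Q properties}, this action respects weights, and
\begin{equation}\label{derivations}
\begin{gathered}
{}[\partial_0(1),P]=[\partial_0(F),P]=0,\qquad[\partial_0(W),P]=-T_\delta P,\\
[\partial_0(\alpha),P]=T_\alpha P\quad(\alpha\in\Lambda_0).
\end{gathered}
\end{equation}
In particular $\BB_0=\ker\partial_0(1)$ is a submodule.

We also need operators in the opposite direction. Let $\iota$ be the automorphism $J_j\mapsto(-1)^jJ_j$ of $\BB$. The substitution $u\mapsto-u$ shows that $\iota\bQ_\lambda\iota=-\bQ_{-\lambda}$. Let $[\Phi]'$ be $(-1)^{k+l}$ times the kernel of
\[
Y_{-\lambda,\lambda}(\iota\Phi;\pi i)\colon H^*(S^{[l]})\to H^*(S^{[k]})[z].
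\]
Then \eqref{kernel} holds for $[\,\cdot\,]'$ too. The second identity again follows from Proposition \ref{commutator}. The first follows from Serre duality, by which exchanging the two Hilbert schemes and inverting $L$ replaces $\sE$ with its dual.

\subsection{The closed formula}

On $\BB\otimes_\QQ\BB$ write $z_1,z_2$ for the two copies of $z$, and put $\lambda_i=L+z_i$. Let
\[
\sZ\colon\BB\otimes\BB\to\cR[z_1,z_2]
\]
be the operator \eqref{gaussian} in two sets of variables, followed by setting all $J_j$ to zero, with translations $m_i$ and contractions $g_{ij}$ given by
\begin{equation}\label{data}
\begin{gathered}
m_1(u)=\lambda_1\Big(\sA(u)-\frac1u\Big)-\lambda_2\sA(x+u),\qquad m_2(u)=\lambda_2\Big(\sA(u)-\frac1u\Big)-\lambda_1\sA(x+u),\\
g_{11}=g_{22}=\sA'(u-u')+\frac1{(u-u')^2},\qquad g_{12}=g_{21}=\sA'(x+u+u').
\end{gathered}
\end{equation}
By \eqref{expansions}, $\sZ$ preserves weights.

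\begin{proposition}\label{trace formula}
For $\Phi_1,\Phi_2\in\BB_0$ we have, expanding in $|q|<|p|<1$,
\[
\sum_{d,r}q^d(-p)^r\int_{S^{[k]}\times S^{[l]}}[\Phi_1](z_1)\cdot[\Phi_2]'(z_2)=(-1)^{n-1}\frac{\Theta^{2n-2}}{\Delta(q)}\,\sZ(\Phi_1\otimes\Phi_2).
\]
\end{proposition}

\begin{proof}
We have $d=k-1$ and $r=l-k-(n-1)$. Translating $w$ by $x$ multiplies the component of an operator from $S^{[k]}$ to $S^{[l]}$ by $p^{l-k}$. So the left hand side is $(-p)^{1-n}$ times
\[
\operatorname{Tr}\ q^{\mathbf k-1}\,Y_{-\lambda_2,\lambda_2}(\iota\Phi_2;\pi i)\,Y_{\lambda_1,0}(\Phi_1;\pi i+x),
\]
where $\mathbf k$ counts the points. We evaluate this by Wick's theorem for traces. We have $\operatorname{Tr}q^{\mathbf k-1}=1/\Delta(q)$, and the normalised trace of $\fa_{-m}(\alpha)\fa_m(\beta)$ is $-m(\alpha,\beta)q^m/(1-q^m)$ for $m>0$. Since
\[
\log\Theta(u)=\log\big(2\sinh\tfrac u2\big)-\sum_{m>0}\frac{q^m}{m(1-q^m)}(e^{mu}+e^{-mu}-2),
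\]
the effect is to replace $2\sinh(u/2)$ by $\Theta(u)$ in every contraction, including those defining $\Gamma$.

As $(\lambda_i,\lambda_j)=2n-2$, the two vertex operators contribute $p^{n-1}\Theta^{2n-2}/\Delta(q)$. The variables of $\Phi_1$ are the Taylor coefficients of $J(\pi i+x+u)$. Because of $\iota$, those of $\Phi_2$ are the Taylor coefficients of $J(\pi i-u)$. From the contractions listed in the proof of Proposition \ref{commutator} we read off the $g_{ij}$ of \eqref{data}, and the translations
\[
m_1(u)+\tfrac12(\lambda_1-\lambda_2),\qquad m_2(u)+\tfrac12(\lambda_2-\lambda_1).
\]
The additional constants are multiples of $1\in H^0(S)$, so they act trivially on $\BB_0$.
\end{proof}

For $P\in\DD_v$ let $\nabla P=P\otimes1-1\otimes P$, acting on $\BB\otimes\BB$. Under the integral in Proposition \ref{trace formula} it acts as multiplication by $P[z_1]-P[z_2]$. Hence
\begin{equation}\label{divisible}
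(z_1-z_2)^j\ \text{ divides }\ \sZ(\nabla P_1\cdots\nabla P_j\,\Psi)\qquad\text{for all }\Psi\in\BB_0\otimes\BB_0 .
\end{equation}
For $R\in\cR[z_1,z_2]$ put
\[
\mathsf C(R)=(-1)^n\frac{\Theta^{2n-2}}{2\Delta(q)}\cdot\big(\text{coefficient of }z_1^nz_2^n\text{ in }R\big).
\]
We write $\sF(\gamma_1,\dots,\gamma_N)$ for the series with $t=1$, and $\sF(\omega\gamma_1,\dots)$ for the series of the numbers in Proposition \ref{residue}(2).

\begin{theorem}\label{closed formula}
For $\gamma_i=\xi(P_i)$ we have
\begin{align*}
\sF(\gamma_1,\dots,\gamma_N)&=\mathsf C\Big((z_1-z_2)^{2-N}\,\sZ(\nabla P_1\cdots\nabla P_N\cdot1)\Big),\\
\sF(\omega\gamma_1,\gamma_2,\dots,\gamma_N)&=-\mathsf C\Big((z_1-z_2)^{3-N}\,\sZ\big(\nabla P_2\cdots\nabla P_N\,(P_1\otimes1+1\otimes P_1)\cdot1\big)\Big).
\end{align*}
\end{theorem}

\begin{proof}
By \eqref{hat} and \eqref{kernel}, $[P\cdot1]=[P\cdot1]'=z^{n+1}P[z]C(z)$. Substitute this in Proposition \ref{residue} and sum using Proposition \ref{trace formula}.
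\end{proof}

\emph{Examples.} The divisor $F=-\xi x_1(F)$ acts on $\BB$ as $z$. We get at once
\[
\sF(F^n,F^n)=(-1)^{n-1}\Theta^{2n-2}/\Delta(q).
\]
Next let $\gamma$ be the class of the subschemes containing a given point. It is represented by $P=x_2(\pt)+\frac12x_1(\pt)^2$. On polynomials in the $(F,J_j)$ and $(\pt,J_j)$, this acts as multiplication by
\[
-z\,(\pt,J_1)-\tfrac12z^2(F,J_1)+\tfrac12z^2(F,J_0)^2 .
\]
These variables have no contractions with each other. So each $\nabla P$ contributes the factor
\[
(z_1^2-z_2^2)\big(3G_2+\tfrac12(\sA'+\sA^2)\big)=(z_1^2-z_2^2)\,q\partial_q\log\Theta,
\]
by the heat equation. With $2n-2$ insertions we find
\[
\sF(\gamma,\dots,\gamma)=\frac{(-1)^{n-1}}n\binom{2n-2}{n-1}\frac{(q\partial_q\Theta)^{2n-2}}{\Delta(q)} .
\]
Both evaluations were obtained by different methods in \cite{Ob18}.

\section{Modularity and the anomaly equations}\label{modularity}

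We first prove Theorems \ref{thmB} and \ref{thmC} for $t=1$. General $t$ is treated in Section \ref{tautological}.

\subsection{The quasi-Jacobi property}

Choose homogeneous lifts $P_i$ of the $\gamma_i$. By Theorem \ref{closed formula}, $\Delta(q)\sF(\gamma_1,\dots,\gamma_N)$ lies in $\Theta^{2n-2}\cR_w$, where $w=\sum|\gamma_i|$. It remains to exclude poles in $x$.

The double series $\sF$ converges absolutely for $0<|q|<|p|<1$. Proposition \ref{residue} applies to every lift $a+jv$ of the curve class. So the coefficient of $q^dp^r$ vanishes unless
\[
(a+jv)^2=2d+2rj+(2n-2)j^2\geq-2\qquad\text{for all }j\in\ZZ .
\]
This forces $r^2\leq4(n-1)(d+1)+(n-1)^2$. A series with this support which converges absolutely at $(p_0,q_0)$ converges for all $p\in\CC^*$ and $0<|q|<|q_0|$. As $|q_0|$ can be taken arbitrarily close to $1$, the function $\sF$ is holomorphic for all $x$. This proves Theorem \ref{thmB} for $t=1$.

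\subsection{The operator $U$}

Differentiating \eqref{data} with respect to $G_2$ will produce the derivation
\[
K=\partial_1(1)
\]
of $\BB$. We now show that it corresponds to $-U$.

For $\gamma=\xi(P)$, let $\tau(\gamma)$ be the coefficient of $z^n$ in $Y(P\cdot1)$. It is well defined by Proposition \ref{residue}(3). Since $F$ acts as $z$, the coefficient of $z^{n-j}$ is $\tau(F^j\gamma)$. By Lemma \ref{injective}, the element
\[
\Phi(\gamma)=P\cdot1\ \in\ \BB/z^{n+1}\BB
\]
depends only on $\gamma$.

\begin{proposition}\label{K is U}
We have $K\Phi(\gamma)=-\Phi(U\gamma)$.
\end{proposition}

\begin{proof}
Choose $\alpha\in\Lambda_0$ with $(\alpha,\alpha)\neq0$, and let $e_\alpha$ denote multiplication by $\alpha$ on each Hilbert scheme. As $\alpha$ is orthogonal to $L$ and $F$, equation \eqref{hat} gives $\tau(e_\alpha\gamma)=[e_\alpha,\tau(\gamma)]$. The kernel of $\tau(\gamma)$ has degree $k+l-n+\deg\gamma$. Hence
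\[
\tau\colon H^*(S^{[n]})\to\Hom\big(H^*(S^{[k]}),H^*(S^{[l]})\big)
\]
also preserves the gradings centred at the middle degree. Both sides are finite dimensional representations of the Lefschetz $\mathfrak{sl}_2$ of $\alpha$, and a map between such representations which commutes with a Borel subalgebra commutes with $\mathfrak{sl}_2$. Therefore
\[
\tau(U_\alpha\gamma)=[U_\alpha,\tau(\gamma)].
\]
By \eqref{U}, $[\fa_m(\alpha),U_\alpha]=(\alpha,\alpha)\fa_m(1)/m$. The Jacobi identity gives
\[
[\fa_m(\alpha),\tau(U_\alpha\gamma)]=\big[U_\alpha,[\fa_m(\alpha),\tau(\gamma)]\big]+\frac{(\alpha,\alpha)}m[\fa_m(1),\tau(\gamma)].
\]
Multiply by $(-1)^m$. By \eqref{modes}, and because $(\alpha,\lambda)=(1,\lambda)=0$, all three terms become polynomials in $m$. Using \eqref{derivations}, their linear coefficients give
\[
-\tau(T_\alpha U_\alpha\gamma)=-\tau(U_\alpha T_\alpha\gamma)-(\alpha,\alpha)\cdot\big(\text{coefficient of }z^n\text{ in }Y(KP\cdot1)\big).
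\]
Now $[T_\alpha,U_\alpha]=U_{T_\alpha\alpha}=-(\alpha,\alpha)U$. So the coefficient of $z^n$ in $Y(KP\cdot1)$ is $-\tau(U\gamma)$. The operator $U$ commutes with multiplication by $F$, since $(F,F)=0$, and $K$ commutes with $z$. Replacing $\gamma$ by $F^j\gamma$, we obtain the corresponding equality for the coefficient of $z^{n-j}$. We conclude by Lemma \ref{injective}.
\end{proof}

For $I=\{i_1,\dots,i_j\}$ let
\[
K_I=[\cdots[K,P_{i_1}],\dots,P_{i_j}]\cdot1\in\BB_0 .
\]
By Proposition \ref{K is U}, modulo $z^{n+1}$ we have
\begin{equation}\label{KI}
K_{\{i\}}\equiv-\Phi(U\gamma_i),\qquad K_{\{i,j\}}\equiv-\Phi(\{\gamma_i,\gamma_j\}).
\end{equation}
Because Theorem \ref{closed formula} involves division by $z_1-z_2$, we need the higher commutators to vanish exactly.

\begin{lemma}\label{triple}
If $|I|\geq3$, then $K_I=0$ in $\BB$.
\end{lemma}

\begin{proof}
By Proposition \ref{K is U} and Lemma \ref{second order}, $K_I$ is divisible by $z^{n+1}$. Now let $n$ vary. Since $\langle v,\pt\rangle=-1$, any polynomial $P$ defines an element $\be\mapsto P(e^{x_1(\pt)}\be)$ of $\DD_v$ for every $n$. Its coefficients are polynomial in $n$, and it equals $P$ whenever $P\in\DD_v$. Extend the $P_i$ to all $n$ in this way. The operators $\bQ$ are polynomial in $n$ as well, so $K_I$ is given by a single element of $\BB[n]$. Its degree in $z$ is bounded, while its value at each $n\geq2$ is divisible by $z^{n+1}$. It vanishes for large $n$, and so for all $n$.
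\end{proof}

\subsection{The anomaly equations}

Put $\Psi=\nabla P_1\cdots\nabla P_N\cdot1$, and let $\mathcal D(\gamma)=\partial_0(\gamma)\otimes1+1\otimes\partial_0(\gamma)$. By \eqref{derivations}, $\Psi$ is killed by $\partial_0(1)$ and $\partial_0(F)$ in either factor. The operators $\mathcal D(W)$ and $\mathcal D(\alpha)$, for $\alpha\in\Lambda_0$, act by applying $-T_\delta$ and $T_\alpha$ to each $P_i$ in turn and summing.

\subsubsection*{The derivative in $\sA$.}
By \eqref{expansions}, the derivatives of $m_1$, $m_2$ and $g_{ij}$ with respect to the generator $\sA$ are $-\lambda_2$, $-\lambda_1$ and $0$. Thus
\[
\frac d{d\sA}\sZ(\Psi)=-\sZ(\mathcal D(W)\Psi).
\]
By Theorem \ref{closed formula}, this says that $d\sF/d\sA=T_\delta\sF$.

\subsubsection*{The derivative in $G_2$.}
The derivatives of $m_1$, $m_2$ and $g_{ij}$ with respect to $G_2$ are $-2(z_1-z_2)u$, $2(z_1-z_2)u$ and $-2$. The contractions therefore contribute the operator
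\[
-2\mathcal D(1)\mathcal D(\pt)-2\mathcal D(F)\mathcal D(W)-\sum_i\mathcal D(e_i)\mathcal D(e^i),
\]
whose first two terms kill $\Psi$. We obtain
\begin{equation}\label{G2}
\frac{d\sF}{dG_2}+\sum_iT_{e_i}T_{e^i}\sF=-2\,\mathsf C\Big((z_1-z_2)^{3-N}\sZ\big((K\otimes1-1\otimes K)\Psi\big)\Big).
\end{equation}
Move $K$ to the right of the $\nabla P_i$. As $K\cdot1=0$, Lemma \ref{triple} gives
\begin{align*}
(K\otimes1-1\otimes K)\Psi={}&\sum_i\Big(\prod_{h\neq i}\nabla P_h\Big)(K_{\{i\}}\otimes1+1\otimes K_{\{i\}})\\
&+\sum_{i<j}\Big(\prod_{h\neq i,j}\nabla P_h\Big)(K_{\{i,j\}}\otimes1-1\otimes K_{\{i,j\}}).
\end{align*}
Every term retains at least $N-2$ factors $\nabla P_h$. By \eqref{divisible}, changing some $K_I$ by an element of $z^{n+1}\BB_0$ changes the argument of $\mathsf C$ in \eqref{G2} by a polynomial in the ideal $(z_1^{n+1},z_2^{n+1})$, which $\mathsf C$ kills. So we may substitute \eqref{KI}. By Theorem \ref{closed formula}, the right hand side of \eqref{G2} is
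\[
-2\sum_i\sF(\omega\,U\gamma_i,\dots)+2\sum_{i<j}\sF(\{\gamma_i,\gamma_j\},\dots),
\]
where the dots stand for the remaining insertions. By Proposition \ref{residue}(2), this equals
\[
-2\sum_i\sF(\psi_i\,U\gamma_i,\dots)+2\sum_{i<j}\sF(U(\gamma_i\gamma_j),\dots).
\]
This is twice the series of integrals of $\sU(\gamma_1,\dots,\gamma_N)$. Indeed, for $t=1$ the divisors $D_I$ with $|I|\geq3$ contribute nothing, as the integrand is constant along the moduli of the tail. This proves Theorem \ref{thmC} for $t=1$.

\subsection{Classes from the moduli space of curves}\label{tautological}

We finish by induction on $N$. The cohomology of $\Mbar_{0,N}$ is spanned by $1$ and by the pushforwards $t$ of classes $t_1\otimes t_2$ on boundary divisors $\Mbar_{0,I\sqcup\bullet}\times\Mbar_{0,I'\sqcup\star}$, where $I\sqcup I'=\{1,\dots,N\}$. We may compute each invariant in the model of Section \ref{curves}, where the spaces of stable maps are Fulton--MacPherson bundles over $\GG$. The boundary divisor pulls back to $D_I+D_{I'}$, and hence
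\begin{equation}\label{splitting}
\sF(t;\gamma_1,\dots,\gamma_N)=\Big(\int t_2\Big)\sF\big(t_1;(\gamma_i)_{i\in I},\gamma_{I'}\big)+\Big(\int t_1\Big)\sF\big(t_2;(\gamma_i)_{i\in I'},\gamma_I\big).
\end{equation}
The weight is additive on products, so Theorem \ref{thmB} follows. The operators $T_\alpha$ are derivations, so the terms of Theorem \ref{thmC} involving them are compatible with \eqref{splitting}.

It remains to check that the restriction of $\sU(\gamma_1,\dots,\gamma_N)$ to
\[
D_{I'}=\Mbar_{0,I\sqcup\bullet}(M(v),\beta)\times\Mbar_{0,I'\sqcup\star}
\]
is the pullback of $\sU((\gamma_i)_{i\in I},\gamma_{I'})$ from the first factor. The normal bundle of $D_{I'}$ has class $-\psi_\bullet-\psi_\star$. So the difference of the two classes is $\prod_{i\in I}\ev_i^*\gamma_i$ times the pullback under $\ev_\bullet$ of
\[
\sum_{I''\subsetneq I',\ |I''|\geq2}D_{I''}\,U(\gamma_{I''})\gamma_{I'\setminus I''}-\psi_\star\,U(\gamma_{I'})-\sum_{i\in I'}\psi_i\,U(\gamma_i)\gamma_{I'\setminus i}.
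\]
Expand this by Lemma \ref{second order}. The coefficients of $U(\gamma_i)\gamma_{I'\setminus i}$ and of $\{\gamma_i,\gamma_j\}\gamma_{I'\setminus\{i,j\}}$ are
\[
\sum_{I''\ni i}D_{I''}-\psi_\star-\psi_i\qquad\text{and}\qquad\sum_{I''\ni i,j}D_{I''}-\psi_\star .
\]
Both vanish by the standard expressions for $\psi$-classes on $\Mbar_{0,I'\sqcup\star}$. This completes the proofs of Theorems \ref{thmB} and \ref{thmC}. \qed

\end{document}
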